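# A Bézout theorem for gradient trajectories

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\gamma(t)$ be a trajectory of the gradient of a real polynomial of degree $d$ in $n$ variables. We prove that an algebraic hypersurface of degree $d$ either contains $\gamma$ or meets it in at most $d^{C(n)}$ points, whatever the coefficients and however long the trajectory. This is a uniform and effective form of the finiteness conjecture for the gradient. More generally, for any polynomial differential equation, autonomous or not, the number of intersections is at most $d^{C(n)}(1+\int\omega\,dt)$, where $\omega$ measures the vorticity of the field.

## 0. Introduction

Let $f$ be a real analytic function on an open subset of $\mathbb R^n$ and let $\gamma$ be a solution of
$$\gamma'(t)=\nabla f(\gamma(t)).$$
If $\gamma$ accumulates at a point $x_0$ of the domain, then it converges to $x_0$ with finite length [Ło]. Kurdyka, Mostowski and Parusiński [KMP] proved that its radial projection from $x_0$ has finite length too, and so settled Thom's gradient conjecture. They also recorded a much stronger statement, the finiteness conjecture of Moussu and Kurdyka. It was recently proved by Ding [Di] and by Do, Jentzen and Kuckuck [DJK2].

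FINITENESS THEOREM. *If $\gamma(t)\to x_0$ and $E$ is subanalytic, then $\{t\ge0;\ \gamma(t)\in E\}$ has finitely many connected components.*

In this paper we bound the number of components. The bound has the form that Bézout's theorem gives for algebraic curves: it is polynomial in the degrees and independent of the coefficients.

A semialgebraic set has *complexity at most $D$* if it is a Boolean combination of sign conditions on at most $D$ real polynomials of degree at most $D$. The complexity of a function is that of its graph. We always take $d,D\ge2$.

THEOREM A. *For each $n$ there is a constant $C$ with the following property. Let $f$ be analytic and semialgebraic on an open subset of $\mathbb R^n$, and let $E\subset\mathbb R^n$ be semialgebraic, both of complexity at most $D$. Then, for every trajectory $\gamma$ of $\nabla f$, the set $\gamma^{-1}(E)$ has at most $D^C$ connected components.*

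The trajectory is considered on its whole interval of existence and may be unbounded. In particular, if $f$ and $Q$ are polynomials of degree at most $d$, then $Q\circ\gamma$ either vanishes identically or has at most $d^C$ zeros. It follows that the total curvature of $\gamma$ is bounded by a power of $d$.

For a general vector field, all further oscillation is accounted for by the antisymmetric part of the Jacobian.

THEOREM B. *For each $n$ there is a constant $C$ with the following property. Let $X(t,x)$ be a vector field on $\mathbb R^n$, polynomial in $(t,x)$ of degree at most $D$. Let $\gamma$ solve $\gamma'=X(t,\gamma)$ on a compact interval $I$, let $\Gamma$ be the convex hull of $\gamma(I)$, and put*
$$\omega(t)=\max_{x\in\Gamma}\big\|D_xX(t,x)-D_xX(t,x)^T\big\|.$$
*If $E\subset\mathbb R^{1+n}$ has complexity at most $D$, then the number of components of $\{t\in I;\ (t,\gamma(t))\in E\}$ is at most*
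$$D^C\Big(1+\int_I\omega(t)\,dt\Big).$$

Nothing is assumed on the size of $X$ or of the symmetric part of its Jacobian. For instance, if $f(t,x)$ is a polynomial, the solutions of $\epsilon x'=\nabla_xf(t,x)$ obey the bound $D^C$ for all time and all $\epsilon>0$. The exponents can be computed from the proof. We have not tried to make them small.

Section 1 introduces the class of curves we work with and a counting lemma. Section 2 discusses earlier work and gives examples, and Section 3 outlines the argument. The proof occupies Sections 4–7. In Section 8 we deduce Theorems A and B and some geometric consequences. Section 9 treats Riemannian metrics.

*Notation and conventions.* The letter $C$ and the symbol $O(\cdot)$ involve constants depending only on $n$. We write $a\lesssim b$ if $a\le D^Cb$, and $a=O^*(b)$ if $|a|\lesssim b$. *Few* means at most $D^C$. A function is called *bounded* if its absolute value is at most $C$. Along a curve, a prime denotes $d/dt$. The distance to the empty set is $\infty$.

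## 1. Simple sets and control functions

We call a subset of $\mathbb R^N$, $N\le C$, *simple* if its complexity is at most $D^C$. A map is simple if its graph is. A *thin* set is a closed simple set with empty interior. We shall use the following consequences of quantifier elimination and cylindrical decomposition in fixed dimension [BPR, Chapters 5, 11, 14].

1. A Boolean combination of few simple sets is simple. So is a set defined from simple sets by a first-order formula of bounded length, with arbitrary real constants.
2. Few simple sets admit an adapted cylindrical decomposition into few simple cells.
3. A simple family of nonempty sets has a simple section. A simple function on $\mathbb R^l$ is $C^2$ off a thin set.

The complement of a thin set has few components, and we often make a construction on each of them separately. Partially defined functions are extended by zero when necessary.

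The maximum of few simple functions is simple, although their sum need not be. For a family $\Phi$ of functions and a vector $\xi$ we therefore put
$$|d\Phi(\xi)|=\max_{\psi\in\Phi}|d\psi(\xi)|.$$

Fix the following simple data: a closed convex set $\Omega\subset\mathbb R^n$, a compact set $K\subset\Omega$, a $C^1$ function $A(y,x)$ on an open neighborhood of $\Omega\times K$, and a map $B:\Omega\to\mathbb R^n$. An analytic curve $\gamma:[0,1]\to K$ is *admissible* if, for all $t$ and all $y\in\Omega$,

$$|\nabla_xA(y,\gamma(t))-\gamma'(t)|+|\nabla_yA(y,\gamma(t))+B(y)|\le|\gamma(t)-y|. \tag{1.1}$$

For a gradient trajectory one takes $A=f(x)$ and $B=0$. For a field of bounded vorticity, $A$ will be the work of the field along the segment $[y,x]$.

Since $\gamma$ is analytic on a compact interval, any simple function of $\gamma(t)$ is globally subanalytic in $t$. It is therefore $C^1$ and monotone on each of finitely many pieces [DM]. We use this without mention to justify integration along $\gamma$.

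In [KMP] the length of a curve is bounded by the increment of a control function. Our control functions will work only in limited regions, which the curve may leave and re-enter. The next lemma lets us combine them.

Let $\mathcal G$ be a family of few bounded simple functions on $\mathbb R^n$, and let $\eta\gtrsim1$. We call $[t_1,t_2]$ a *loop* if
$$|g(\gamma(t_2))-g(\gamma(t_1))|\le\eta\quad\text{for all }g\in\mathcal G.$$

LEMMA 1.1. *Let $\mu$ be a measure without atoms on an interval $I\subset[0,1]$. If $\mu(J)\lesssim1$ for all loops $J\subset I$, then $\mu(I)\lesssim1$.*

*Proof.* Take a cylindrical decomposition of $\mathbb R^n$ adapted to the sets $\{g\ge m\eta\}$, $g\in\mathcal G$, $m\in\mathbb Z$. It has few cells. Two times at which $\gamma$ lies in the same cell bound a loop. So the convex hull of the set of times in $I$ spent in one cell has measure $\lesssim1$. These hulls cover $I$. □

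## 2. Earlier work and examples

In the plane, bounds of Bézout type come from Khovanskii's version of Rolle's theorem [Kh], which requires the trajectory to be a separating hypersurface. In higher dimension D'Acunto and Kurdyka [DK] bounded the length of a gradient trajectory in the unit ball by $O(d^{n-1})$. Finite spherical length was extended to all o-minimal structures in [DJK1]. Non-oscillation in dimension three was long known only in special cases, such as that of Sanz [Sa].

The theorem of [Di] covers analytic functions and metrics, and that of [DJK2] covers potentials definable in any o-minimal structure. Both assert finiteness for each trajectory and give no bound. We know of no earlier bound as in Theorem A for $n\ge3$.

For arbitrary polynomial fields, Novikov and Yakovenko [NY] bounded the number of intersections by $(2+R)^b$. Here $R$ bounds the coefficients and the size of the arc in space-time, and $b$ is an iterated exponential in the dimension and the degree. Bounds polynomial in the degree of the hypersurface were obtained in [Bi] for compact arcs of certain fields with algebraic coefficients; see also [BS]. These estimates depend on the arc.

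*Relation to Ding's proof.* The geometry of our proof is essentially that of [Di], where the following ideas appear:

- coordinates on normal spheres and normal balls along a graph, with a correction that cancels the mixed terms of the metric;
- qualitative forms of Lemmas 4.1 and 4.2 below;
- levels on the spheres that can be crossed in one direction only, and their extension into the balls.

In [Di] these are used on a tail of one trajectory, along an ultrafilter, to reach a contradiction. We add three things. The estimates are proved on explicit regions with polynomial constants, and in a form which gives *small* variation when the control functions change little (Proposition 6.4). The regions are combined through loops, which keeps the total polynomial. Finally, the potential is replaced by the two-point function in (1.1), which allows vorticity. We prove all the estimates we need and do not use the Finiteness Theorem.

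*Example* 2.1. The exponent in Theorem A is at least $n$. Let $f=\frac12\sum\lambda_ix_i^2$ with the $\lambda_i$ linearly independent over $\mathbb Q$. The trajectory $x_i=\exp(\lambda_it)$ lies in no algebraic hypersurface, and any $\binom{n+d}{n}-1$ of its points lie on a hypersurface of degree $d$.

*Example* 2.2. Uniform rotation of the plane shows that linear growth in $\int\omega$ is necessary in Theorem B. The convex hull is necessary too. The field $(2-|x|^2)(-x_2,x_1)$ has the unit circle as a periodic orbit, and its vorticity vanishes on that circle.

## 3. Outline of the proof

We show that every continuous bounded simple function $\varphi$ has variation $\lesssim1$ along $\gamma$. There is a thin set $Z$ with $|\nabla\varphi|\lesssim1/\operatorname{dist}(\cdot,Z)$, and we argue by induction on $\dim Z$. The induction hypothesis confines $\gamma$ to a narrow neighborhood of a smooth piece $S=\{\sigma(u)\}$ of $Z$. Let $r$ be the distance to $S$.

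Few hypersurfaces $r=\rho_j(u)$, called walls, divide this neighborhood. Between the walls we use an outer chart, consisting of $u$, $r$ and a direction. Each tube $r\le2^m\rho_j(u)$ has an inner chart. Both are instances of one construction, given in Section 5. In Section 6 we find control functions for each chart.

There may be $D^C$ walls, and each passage through one of them could restart the motion below it. Counting passages wall by wall would thus give a bound exponential in $D^C$. We consider instead a loop and the highest region it reaches. If this region is near a wall, the loop lies in one tube, and the control functions of that tube show that it hardly moves. If the region is far from the walls and the loop also descends to the wall below, then the loop crosses a long shell both outward and inward. This forces it across a level that it cannot recross, which is impossible for a loop.

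3.1. *The order of the constants.* In Section 7 we choose, in this order,
$$\varepsilon_1,\quad\varepsilon_2,\quad L_0,\quad L,\quad\varepsilon,\quad\eta.$$
The integers $L_0,L$ are large and the other numbers are small. Each has only to beat constants $\lesssim1$ that come from objects constructed before it. So all of them and their inverses are $\lesssim1$. The large number $2^L$ occurs only as a coefficient, and coefficients do not affect complexity. For the same reason no estimate depends on the auxiliary radius $\kappa>0$.

## 4. Derivatives of simple functions

LEMMA 4.1. *For a simple function $\psi$ on $\mathbb R^l$, $l\ge1$, there is a nonempty thin set $Y$ off which $\psi$ is $C^2$ and*
$$|\nabla\psi(p)|\operatorname{dist}(p,Y)\lesssim|\psi(p)|.$$

*Proof.* Choose $Y$ so that off $Y$ the function $\psi$ is $C^2$ and the signs of $\psi$, of $\partial_i\psi$ and, where $\psi\ne0$, of $\partial_i(\partial_i\psi/\psi)$ are locally constant. Suppose $\psi(p)\neq0$ and put $R=\frac12\operatorname{dist}(p,Y)\,|\partial_i\psi/\psi|(p)$. Along one of the two directions of the $i$-th axis, $|\partial_i\psi/\psi|$ does not decrease until we meet $Y$. Restricting $|\psi|$ to a segment, we get a simple function $h>0$ on $[0,1]$ with $|h'/h|\ge R$.

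It satisfies a nontrivial polynomial equation $\sum a_j(s)h(s)^j=0$ of degree $m\lesssim1$. The nonzero $a_j$ have few complex roots. So there is an interval $J$ of length $\gtrsim1$ on which each of them varies by a factor of at most $2$. At each point of $J$ the two largest terms of the equation have ratio at most $m$ in absolute value. Hence $\log h(J)$ is covered by few intervals of length $\lesssim1$, one for each pair of terms. This gives $R|J|\lesssim1$. □

The constant in Lemma 4.1 remains valid when $Y$ is enlarged.

LEMMA 4.2. *Let $H(p,\theta)$ be a simple $C^1$ function on an open subset of $\mathbb R^l\times M$, where $M$ is a unit sphere or an interval $(-C,C)$. Let $E$ be a simple subset of the domain on which $H$ is bounded. There are a thin set $Y$ and a family $\Phi$ of at most $C$ bounded simple functions of $p$ such that*
$$|\partial_pH(p,\theta)\,\xi|\le C\,(1+|\nabla_\theta H(p,\theta)|)\,|d\Phi(\xi)|$$
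*for $(p,\theta)\in E$, $p\notin Y$ and $\xi\in\mathbb R^l$.*

*Proof.* For a simple section $\theta(p)$ of $E$ we have, off a thin set,
$$\partial_pH(p,\theta(p))=d[H(p,\theta(p))]-\langle\nabla_\theta H,d\theta\rangle. \tag{4.1}$$
Let $\mathcal A_p$ be the set of covectors $\partial_pH/(1+|\nabla_\theta H|)$ at the points of $E$ over $p$.

Suppose that $\mathcal A_p$ contains covectors of arbitrarily large norm for all $p$ in a cube. For each $R$ choose a section along which the norm exceeds $R$. Its complexity is bounded independently of $R$. The bounded functions $H(p,\theta(p))$ and $\theta(p)$ have few intervals of monotonicity on each line. So the integrals of the norms of their differentials over the cube are bounded independently of $R$. This contradicts (4.1).

Thus $\mathcal A_p$ is relatively compact for $p$ off a thin set. Choose in $\mathcal A_p$ a basis of its span whose volume is at least half the supremum of such volumes. By Cramer's rule, every element of $\mathcal A_p$ has coordinates of absolute value at most $2$ in this basis. The basis comes from at most $l$ simple sections $\theta_j(p)$. By (4.1) we may take for $\Phi$ the coordinates of the $\theta_j$ and the functions $H(p,\theta_j(p))$. □

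LEMMA 4.3. *Let $U\subset\mathbb R^k$ be open and simple, $Y_0\subset\mathbb R^{k+1}$ thin, and $\Phi$ a family of few bounded simple functions on $U\times(0,\infty)$. Let $1\ge\varepsilon_0\gtrsim1$ and $\kappa>0$. There are a thin set $Y\supset\partial U$, a number $\varepsilon'\gtrsim1$ and, on each component of $U\setminus Y$, few simple $C^2$ functions $0<\rho_1<\rho_2<\cdots$, one of them equal to $\kappa$, such that over this component:*

(a) *the graphs of the $\rho_j$ contain $Y_0\cap\{r>0\}$;*

(b) *if $\kappa\le r\le\varepsilon'\operatorname{dist}(u,Y)$ and $r$ lies in no interval $(\rho_j(u)/2,\,2\rho_j(u))$, then*
$$\operatorname{dist}((u,r),Y_0)\ge r/10,\qquad r|\nabla\psi(u,r)|\le\varepsilon_0\quad(\psi\in\Phi).$$

We call the $\rho_j$ *walls*.

*Proof.* We may assume that the functions of $\Phi$ are $C^1$ off $Y_0$. A cylindrical decomposition gives walls satisfying (a).

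For $\psi\in\Phi$ and $u$ off a thin set we have $\int|\partial_r\psi|\,dr\lesssim1$. Hence $\{r;\ r|\partial_r\psi|\ge\varepsilon_0/2\}$ consists of few points and intervals, of total logarithmic length $\lesssim1$. Add as walls their left endpoints multiplied by $2^m$, for $0\le m\lesssim1$, and add $\kappa$. Enlarge $Y$ so that the walls are ordered and satisfy Lemma 4.1. At a point as in (b) we now have $r|\partial_r\psi|\le\varepsilon_0/2$. Each wall varies by a factor $1+O^*(\varepsilon')$ on the ball of radius $r$ about $u$, and this gives the distance estimate.

It remains to bound $\nabla_u\psi$. Consider the set of $r\ge\kappa$ such that $(u,r)\notin Y_0$, $r|\partial_r\psi|\le1$ and $r|\nabla_u\psi|\ge\varepsilon_0/2$. Where it is nonempty, choose in it a simple function $r(u)$ which is at most twice its infimum. After enlarging $Y$, Lemma 4.1 gives
$$\frac{\varepsilon_0}{2r(u)}\le\big|\nabla[\psi(u,r(u))]\big|+\frac{|\nabla r(u)|}{r(u)}\lesssim\frac1{\operatorname{dist}(u,Y)}.$$
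So the infimum is $\gtrsim\operatorname{dist}(u,Y)$, and (b) follows for small $\varepsilon'$. □

## 5. Spherical charts

A *chart* consists of an open simple set $P\subset\mathbb R^l$, $l\le n$, a simple $C^2$ map
$$\Sigma=(\sigma,\rho):P\to\Omega\times(0,\infty),\qquad|\xi|\le|d\Sigma(\xi)|\le C|\xi|,$$
and a simple $C^1$ orthonormal frame $N(p)$ of the normal space of $\Sigma$ in $\mathbb R^{n+1}$. For $\theta\in S^{n-l}$ write $\nu=N(p)\theta=(\bar\nu,\nu_0)\in\mathbb R^n\times\mathbb R$. When $\nu_0<1$, put
$$q=\frac{\rho}{1-\nu_0},\qquad x(p,\theta)=\sigma+q\bar\nu.$$
In the upper half-space model of hyperbolic space, $x$ is the endpoint of the geodesic leaving $\Sigma(p)$ in the direction $\nu$.

We have $(x,q)=\Sigma+q\nu$, so that
$$(dx,dq)-\nu\,dq=d\Sigma+q\,d\nu.$$
The right side is orthogonal to $\nu$. Hence $\langle(dx,dq),\nu\rangle=dq$, and the left side has norm $|dx|$. Therefore
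$$|dx|^2=|d\Sigma+qN\,d\theta+q\,(dN)\theta|^2. \tag{5.1}$$

Let $\mathcal E=\{(p,\theta);\ \nu_0\le\frac12,\ x(p,\theta)\in K\}$. Its fibers over $P$ are compact, and $\rho/2\le q\le2\rho$ on it. Near $\mathcal E$ define
$$F(p,\theta)=A(\sigma(p),x(p,\theta)),\qquad v=1+\frac{|\nabla_\theta F|}{\rho^2},\qquad\beta=\langle B(\sigma),d\sigma\rangle.$$
To a function $c(p)$ we associate the vector field $V_c$ on $P$ given by
$$\langle d\Sigma(V_c),d\Sigma(\xi)\rangle=\beta(\xi)+dc(\xi). \tag{5.2}$$

Let $Y\supset\partial P$ be thin and let $0<\varepsilon\le1$. Let $\Phi$ be a family of few bounded simple functions, $C^1$ on $P\setminus Y$, which contains the entries of $N$. A point $p\in P$ is *regular* for $(Y,\Phi,\varepsilon)$ if
$$\operatorname{dist}(p,Y)\ge\rho/10,\qquad\rho|\nabla\psi|\le\varepsilon\quad(\psi\in\Phi).$$
A *regular arc* is a compact time interval $J$ together with a globally subanalytic $C^1$ lift $(p(t),\theta(t))\in\mathcal E$ of $\gamma|_J$ for which every $p(t)$ is regular. Along it we put $e=1+|d\Phi(p')|$.

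LEMMA 5.1. *On a regular arc,*
$$|\theta'|\le C(v+e),\qquad\langle\nabla_\theta F,\theta'\rangle\ge\rho^2v\,(v/4-Ce). \tag{5.3}$$
*Given few simple functions $c(p)$, one can enlarge $Y$ so that, for each of them and on every regular arc,*
$$|p'-V_c|\lesssim\rho(v+e)+\frac{|F-c|}{\rho}. \tag{5.4}$$

*Proof.* By (1.1) and $|x-\sigma|\le2\rho$,
$$\langle\gamma',dx\rangle=dF+\beta+O(\rho)(|dp|+\rho|d\theta|).$$
We compute the left side by polarizing (5.1), and we use $|N'|\le Ce$. On vectors tangent to the sphere we get
$$q^2\theta'=\nabla_\theta F+O(\rho^2e),$$
which gives (5.3).

On a vector $\xi$ tangent to $P$ the left side equals
$$\langle d\Sigma(p'),d\Sigma(\xi)\rangle+q\langle d\Sigma(p'),dN(\xi)\theta\rangle+O\big(\rho(|\theta'|+e)|\xi|\big).$$
By the symmetry of the second fundamental form, the middle term is $q\langle d\Sigma(\xi),N'\theta\rangle=O(\rho e|\xi|)$. Therefore
$$|p'-V_c|\le C\rho(v+e)+|\partial_pF-dc|.$$

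Choose a simple section $\theta_c(p)$ of $\mathcal E$ maximizing the ratio $|\partial_pF-dc|/(\rho^2v+|F-c|)$ on each fiber. Put $h(p)=F(p,\theta_c(p))-c(p)$. Along this section
$$\partial_pF-dc=dh-\langle\nabla_\theta F,d\theta_c\rangle.$$
Enlarge $Y$ so that Lemma 4.1 holds for $h$ and for the coordinates of $\theta_c$. At a regular point the maximal ratio is then $\lesssim1/\rho$. This proves (5.4). □

We shall use (5.3) as follows. Let $H=h(p,F(p,\theta))$, where $h(p,c)$ satisfies $\partial_ch>0$. Suppose that the inequality of Lemma 4.2 holds for $H$ and $\Phi$ at a point of a regular arc. Then at that point
$$H'\ge W(v/4-Ce)-Ce,\qquad\text{where }W=\rho^2v\,\partial_ch. \tag{5.5}$$
Indeed, $|\nabla_\theta H|\le W$, so $|\partial_pH\,p'|\le C(1+W)e$.

## 6. Estimates on a regular arc

Fix a chart and a bounded simple function $\varphi$ on $\mathbb R^n$. We shall construct families $\Phi_1\subset\Phi$ and a thin set $Y$, enlarging $Y$ as we go. None of them depends on $\varepsilon$, which is chosen last. Arcs in this section are regular for the final triple $(Y,\Phi,\varepsilon)$.

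LEMMA 6.1. *Over each component of $P\setminus Y$ there are few simple $C^1$ functions $c_1<\dots<c_M$ such that on $\mathcal E$*
$$c_1\le F\le c_M,\qquad\min_i|F-c_i|\le C\rho^2v. \tag{6.1}$$
*On each strip $c_i(p)<c<c_{i+1}(p)$ which contains a value of $F|_{\mathcal E}$, there is a bounded simple $C^1$ function $s_i(p,c)$ with $\partial_cs_i>0$ and*
$$\rho^2v\,\partial_cs_i(p,F)\ge1\quad\text{whenever }c_i<F<c_{i+1}. \tag{6.2}$$

*Proof.* For each value $c$ of $F$ on the fiber of $\mathcal E$ over $p$, choose a point $\theta(p,c)$ of that level which minimizes $|\nabla_\theta F|$. Decompose the set of these $(p,c)$ so that on each open cell $\theta$ is $C^2$ and the $c$-derivatives of its coordinates have constant signs. A signed sum $s$ of these coordinates satisfies $\partial_cs\ge|\partial_c\theta|$. Differentiating $F(p,\theta(p,c))=c$ gives $|\nabla_\theta F|\,|\partial_c\theta|\ge1$, and (6.2) follows by minimality.

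Refine the cells so that $\partial_c^2s$ has constant sign, and let the $c_i$ be the resulting graphs. The function $\partial_cs$ is positive and monotone in $c$, with bounded integral. So $\partial_cs\le C/\min_i|c-c_i|$, and (6.1) follows. □

Put
$$z_i=\frac{F-c_i}{c_{i+1}-c_i},\qquad\Delta_i=\frac{c_{i+1}-c_i}{\rho^2},\qquad V_i=V_{c_i}.$$
Let $\Phi_1$ consist of the entries of $N$ and of the families given by Lemma 4.2 for the following functions:

- $s_i(p,F)$ and $z_i$, on the part of $\mathcal E$ where $c_i<F<c_{i+1}$;
- $\varphi(x(p,\theta))$, on the part of $\mathcal E$ where $\varphi$ is $C^1$ near $x$ and $\rho|\nabla\varphi|\le5$.

In this section
$$e=1+|d\Phi_1(p')|,\qquad e_i=1+|d\Phi_1(V_i)|.$$
Note that $e_i$ is a simple function of $p$. By Lemmas 4.1 and 5.1 we may assume that, at regular points and on regular arcs respectively,
$$|V_i-V_j|\lesssim\frac{|c_i-c_j|}{\rho},\qquad|e-e_i|\lesssim\varepsilon\Big(v+e+\frac{|F-c_i|}{\rho^2}\Big). \tag{6.3}$$

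Call the index $i$ a *barrier* if $\Delta_i\ge C_0e_i$, where $C_0\ge1$ is a large constant depending only on $n$. Enlarge $Y$ so that the signs of $\Delta_i-C_0e_i$ and of $\Delta_i-\Delta_j$ are constant on the components of $P\setminus Y$.

LEMMA 6.2. *At a point of a regular arc where $\frac13\le z_i\le\frac23$ we have $\Delta_i\le Cv$. If $i$ is a barrier, then also $z_i'>0$.*

*Proof.* The first claim follows from (6.1). For a barrier, (6.3) then gives
$$e\le2e_i+O^*(\varepsilon)v\le\big(2C/C_0+O^*(\varepsilon)\big)v.$$
Apply (5.5) to $z_i$, with $W=v/\Delta_i\ge1/C$. □

Divide the indices into *groups*, putting $i$ and $i+1$ together unless $i$ is a barrier. Label each group by its least index. We say that an arc *lies in group $a$* if $F$ stays between the middle levels $(c_i+c_{i+1})/2$ of the barriers adjacent to this group, equality allowed. By Lemma 6.2 a regular arc meets the middle level of a barrier at most once. So it splits into few arcs, each lying in one group.

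LEMMA 6.3. *On a regular arc lying in group $a$,*
$$e\le2e_a+O^*(\varepsilon)v,\qquad e_a\le2e+O^*(\varepsilon)v, \tag{6.4}$$
*and every $C^1$ function $\psi$ of $p$ satisfies*
$$|\psi'-d\psi(V_a)|\lesssim\rho|\nabla\psi|\,(v+e). \tag{6.5}$$

*Proof.* If $i$ is not a barrier, then $|e_{i+1}-e_i|\lesssim\varepsilon\Delta_i\lesssim\varepsilon e_i$. Hence, for small $\varepsilon$, all indices of the group satisfy $e_i\le2e_a$ and $|c_i-c_a|\lesssim\rho^2e_a$. One of the levels $c_i$ nearest to $F$ belongs to the group. By (6.1),
$$|F-c_a|\lesssim\rho^2(v+e_a).$$
Now (6.3) gives (6.4), and (5.4) gives $|p'-V_a|\lesssim\rho(v+e)$. □

We write $[g]_J$ for the increment of $g$ between the endpoints of an arc $J$.

PROPOSITION 6.4. *There are a triple $(Y,\Phi,\varepsilon)$, with $\Phi\supset\Phi_1$ and $\varepsilon\gtrsim1$, and a family $\mathcal G$ of few bounded simple functions on $\mathcal E$, such that on every regular arc $J$*
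$$\int_J\big(v+|\theta'|+|d\Phi(p')|\big)\,dt\lesssim|J|+\max_{g\in\mathcal G}|[g]_J|. \tag{6.6}$$
*The same bound holds for $\int_J|\nu'|\,dt$, and for the integral of $|(\varphi\circ\gamma)'|$ over the times in $J$ at which $\varphi$ is $C^1$ near $\gamma(t)$ and $\rho|\nabla\varphi|\le5$. In particular all these integrals are $\lesssim1$.*

We call $\mathcal G$ the family of *control functions* of the chart.

*Proof.* Fix a group $a$. Subdivide the strips carrying the functions $s_i$ into graphs and strips $c^-(p)<c<c^+(p)$, so that on each new strip $\partial_cs_i-1/(\rho^2e_a)$ has constant sign. On such a strip put
$$\Psi=s_i\quad\text{if }\partial_cs_i\le\frac1{\rho^2e_a},\qquad\Psi=\frac{c-c^-}{\rho^2e_a}\quad\text{otherwise.}$$
In both cases $\Psi$ is bounded, and $\Psi=h(p,s_i)$ with $0<\partial_sh\le1$. Let $\Psi^\pm(p)$ be its limits as $c\to c^\pm$.

Form $\Phi$ by adding to $\Phi_1$, for all groups, strips and graphs:

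- the functions $\Psi^\pm$;
- the families of Lemma 4.2 for the functions $h(p,s)$;
- the families of Lemma 4.2 for $(F-c(p))/\rho^2$ on $\mathcal E\cap\{F=c(p)\}$, where $c(p)$ is any graph of the subdivision, including the $c_i$.

Enlarge $Y$ so that all these functions are $C^1$ and the signs of $d\psi(V_a)$, $\psi\in\Phi$, are locally constant off $Y$. Put $\bar e=1+|d\Phi(p')|$.

Suppose first that $J$ lies in group $a$. At a time when $(p,F)$ is in one of the strips, (5.5), (6.2) and (6.4) give
$$s_i'\ge W(v/8-Ce_a),\qquad W=\rho^2v\,\partial_cs_i\ge1.$$
Hence
$$\Psi'\ge\min(W,v/e_a)\,(v/8-Ce_a)-C\bar e.$$
If $v\ge16Ce_a$, the first term on the right is at least $v/16$. Otherwise it is at least $-Cv\ge-16C^2e_a$. In both cases (6.4) yields
$$\Psi'\ge v/32-O(\bar e). \tag{6.7}$$
On a time interval where $F=c(p)$ for one of the graphs, apply (5.5) to $(F-c)/\rho^2$ and $\Phi$. We get $0\ge v(v/4-C\bar e)-C\bar e$, so $v=O(\bar e)$ there.

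Extend each $\Psi$ by $\Psi^-$ below its strip and by $\Psi^+$ above it. The extension is continuous, because $\Psi$ is monotone in $c$ and the $\Psi^\pm$ are continuous. Let $\mathcal L$ be the sum of the extended functions $\Psi(p,F)$ constructed for the group $a$. The derivatives of the $\Psi^\pm$ along the arc are $O(\bar e)$. So, except at finitely many times,
$$v\le32\mathcal L'+O^*(\bar e). \tag{6.8}$$

For $\psi\in\Phi$ the sign of $d\psi(V_a)$ is constant on $J$. Therefore (6.5) gives
$$\int_J|\psi'|\le|[\psi]_J|+O^*(\varepsilon)\int_J(v+\bar e). \tag{6.9}$$
Let $\mathcal G$ contain $\Phi$ and the summands of $\mathcal L$, for all $a$. Integrate (6.8) and insert (6.9), summed over $\Phi$. We obtain
$$\int_J(v+\bar e)\lesssim|J|+\max_{\mathcal G}|[g]_J|+\varepsilon\int_J(v+\bar e).$$
For small $\varepsilon$ the last term is absorbed. With (5.3) this proves (6.6) for an arc lying in one group.

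A general regular arc splits into few such arcs, so the left side of (6.6) is always $\lesssim1$. Add to $\mathcal G$ the functions $\operatorname{sign}(z_i-\frac12)$. If one of them has a nonzero increment, the right side of (6.6) is at least $1$. If none has, the arc lies in one group by Lemma 6.2. This proves (6.6).

Finally, $|\nu'|\le C(|\theta'|+e)$. By the choice of $\Phi_1$ the same bound holds for $|(\varphi\circ\gamma)'|$ at the stated times. □

## 7. Proof of the main estimate

THEOREM 7.1. *Let $\gamma$ be admissible. Every continuous bounded simple function on $\mathbb R^n$ has variation $\lesssim1$ along $\gamma$. For every simple set $E\subset\mathbb R^n$, the set $\gamma^{-1}(E)$ has few components.*

We prove the following assertion by induction on $k$, for $-1\le k\le n-1$.

$(\mathrm V_k)$ *Let $Z\subset\mathbb R^n$ be simple, $\dim Z\le k$, and let $\varphi$ be bounded and simple. Consider the times at which $\varphi$ is $C^1$ near $\gamma(t)$ and $|\nabla\varphi|\operatorname{dist}(\gamma(t),Z)\le1$. The integral of $|(\varphi\circ\gamma)'|$ over these times is $\lesssim1$.*

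For $Z=\emptyset$ the condition means $\nabla\varphi=0$, so $(\mathrm V_{-1})$ is trivial. By scaling $\varphi$ we may replace $\le1$ by $\lesssim1$ in the condition. Moreover $(\mathrm V_k)$ implies:

$(\mathrm V'_k)$ *If such a $\varphi$ is continuous on an open set $\mathcal O$, and $|\nabla\varphi|\operatorname{dist}(\cdot,Z)\lesssim1$ almost everywhere in $\mathcal O$, then $\varphi\circ\gamma$ has variation $\lesssim1$ on $\gamma^{-1}(\mathcal O)$.*

Indeed, for almost every $w\in\mathbb R^n$ the curve $\gamma+w$ meets the thin set where $\varphi$ is not $C^1$ in a null, hence finite, set of times. Apply $(\mathrm V_k)$ to $\varphi(\cdot+w)$ and $Z-w$. Then let $w\to0$ and use the lower semicontinuity of the variation on finite unions of compact intervals in $\gamma^{-1}(\mathcal O)$.

Assume now $(\mathrm V_{k-1})$, where $0\le k<n$.

7.1. *Reduction to a graph.* Projecting $Z$ onto the convex set $\Omega$ increases neither its dimension nor its distance from any point of $K$. So we may assume $Z\subset\Omega$.

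Up to a simple set of smaller dimension, $Z$ is a union of few simple $C^2$ graphs $S=\sigma(U)$. Here $U\subset\mathbb R^k$ is open, $|d\sigma|\le C$, and after a permutation of coordinates the first $k$ coordinates of $\sigma(u)$ are $u$. To see this, partition the smooth part of $Z$ according to the largest Plücker coordinate of the tangent space, and take cylindrical decompositions. Since the distance to a union is the minimum of the distances, it suffices to treat $Z=S$.

Put $r(x)=\operatorname{dist}(x,S)$ and fix $\kappa>0$. Let $\mu$ be the measure $|(\varphi\circ\gamma)'|\,dt$ restricted to the times at which $\varphi$ is $C^1$ near $\gamma(t)$ and
$$|\nabla\varphi|\max(r,\kappa)\le1. \tag{7.1}$$
We shall show that $\mu([0,1])\lesssim1$ uniformly in $\kappa$. Letting $\kappa\to0$ then gives $(\mathrm V_k)$.

7.2. *Charts, walls and shells.* The *outer chart* is $\Sigma(u,r)=(\sigma(u),r)$ on $U\times(0,\infty)$. Here $\nu_0=0$ and $q=r$. Proposition 6.4 gives a triple $(Y_1,\Phi,\varepsilon_1)$. From now on $c_i,z_i,\Delta_i,V_i,e_i$ refer to this chart.

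Lemma 4.3, applied to this triple, gives a thin set $Y\subset\mathbb R^k$ and walls $\rho_1<\rho_2<\cdots$, one of which is $\kappa$. If $\rho_j$ is the last wall, put $\rho_{j+1}=\infty$. We work over each component of $U\setminus Y$ separately. Over it, the region $\rho_j<r<\rho_{j+1}$ is connected and misses $Y_1$. So the levels, barriers and groups are well defined throughout this region.

For $\tau=2^m\rho_j$, the *inner chart* of $\tau$ is $u\mapsto(\sigma(u),\tau(u))$, on the set where $|\nabla\tau|<1$, less a thin set. Its normal space at $u$ is the orthogonal complement of
$$\{(d\sigma(\xi),\ r\,d\log\rho_j(\xi));\ \xi\in\mathbb R^k\},\qquad r=\tau(u).$$
This space depends only on $j$ and $p=(u,r)$, and it makes sense for every $r>0$. Choose a simple orthonormal frame $N^j(p)$ of it. The formulas of Section 5 then define a function $F^j(p,\theta)$ and a set $\mathcal E^j$. Their restrictions to $r=\tau(u)$ are the $F$ and $\mathcal E$ of the inner chart of $\tau$.

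For $\rho_j<r<\rho_{j+1}$ put $z_i^j=(F^j-c_i)/(c_{i+1}-c_i)$. Let $\Phi^j$ consist of $\Phi$, the entries of $N^j$, and the families of Lemma 4.2 for the $z_i^j$ on $\mathcal E^j\cap\{\frac13\le z_i^j\le\frac23\}$. Put
$$e_i^j=1+|d\Phi^j(V_i)|\ge e_i,\qquad\lambda_i=d\log(r/\rho_j)(V_i).$$
Choose a thin set $Y_2$, containing $Y_1$ and the graphs of the walls, off which $\Phi^j$ is $C^1$, the estimates of Lemma 4.2 hold, and the signs of
$$\lambda_i,\qquad\Delta_i-C_0e_i^j,\qquad d\psi(V_i)\quad(\psi\in\Phi^j) \tag{7.2}$$
are locally constant. Apply Lemma 4.3 to $(Y_2,\Phi^j,\varepsilon_2)$, with $\varepsilon_2\le\varepsilon_1$ small. We call the resulting walls *secondary*. Let $M'\lesssim1$ bound their number for all $j$ and all components.

Take a large integer $L_0$ and put $L=(M'+1)(L_0+2)$. From now on $\tau$ denotes one of the few functions $2^m\rho_j$ with $0\le m\le2L+1$. Enlarge $Y$ so that these functions and the secondary walls are in a fixed order over each component. By the pigeonhole principle, each of the two ranges
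$$2\rho_j\le r\le2^{L+1}\rho_j,\qquad2^{L+1}\rho_j\le r\le2^{2L+1}\rho_j \tag{7.3}$$
contains a *shell* $\mathcal S=\{\tau\le r\le2^{L_0}\tau\}$ with no secondary wall in $(\tau/2,\,2^{L_0+1}\tau)$. A shell is connected and misses $Y_2$. We only use shells lying below $\rho_{j+1}$. On these the signs (7.2) are constant.

Apply Proposition 6.4 to every inner chart. When $\tau$ is the bottom of a shell, also apply Lemma 5.1 to its inner chart, with the restrictions of $\Phi^j$ and of the $c_i$ to the graph of $\tau$. Add all the resulting thin sets to $Y$. Finally enlarge $Y$ so that Lemma 4.1 holds for the entries of $d\sigma$, for the $\tau$ and their partial derivatives, and for all the bounded functions of $u$ just obtained. The set $Y$ is now fixed.

7.3. *A neighborhood of the graph.* Put
$$Z'=\overline S\cap(Y\times\mathbb R^{n-k}),\qquad\delta(x)=\operatorname{dist}(x,Z').$$
Then $\dim Z'<k$ and $Z'\supset\overline S\setminus S$. Lifting to $S$ a shortest segment from $u$ to $Y$, we see that
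$$\operatorname{dist}(u,Y)\le\delta(\sigma(u))\le C\operatorname{dist}(u,Y).$$
For $k=0$ we have $\delta=\infty$, and the statements about $u$ below are trivial.

For small $\varepsilon$ let $\mathcal O=\{x;\ \max(r,\kappa)<2\varepsilon\delta\}$. A point of $\overline S$ nearest to $x\in\mathcal O$ has the form $\sigma(u)$, with $\operatorname{dist}(u,Y)$ comparable to $\delta(x)$. On the ball of radius $2r$ about $u$, the Hessian of $|x-\sigma|^2$ is $2\,d\sigma^Td\sigma+O^*(\varepsilon)$. So $u=u(x)$ is unique, and it is a $C^1$ function with bounded differential. When $r>0$, this lifts $x$ to the outer chart, with $p=(u,r)$.

Next let $\mathcal O_\tau=\{x\in\mathcal O;\ r<\frac32\tau(u),\ \tau(u)<5\varepsilon\delta\}$. For $x\in\mathcal O_\tau$ consider
$$Q(w)=\frac{|x-\sigma(w)|^2+\tau(w)^2}{2\tau(w)},\qquad|w-u|\le4\tau(u).$$
On this ball $\tau/\tau(u)-1$, $\nabla\tau$, $\tau\,d^2\tau$ and $\tau\,d^2\sigma$ are all $O^*(\varepsilon)$. Hence $\tau\,d^2Q=d\sigma^Td\sigma+O^*(\varepsilon)$. Also $Q<2\tau(u)$ at the center and $Q>3\tau(u)$ on the boundary. So $Q$ has a unique critical point $\tilde u(x)$, which is its minimum. This point is a $C^1$ function of $x$ with bounded differential.

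Put $q=Q(\tilde u)$ and $\nu=(x-\sigma(\tilde u),\,q-\tau(\tilde u))/q$. Then $|\nu|=1$, and $dQ(\tilde u)=0$ says that $\nu$ is normal to the inner chart. Moreover
$$\frac1{1-\nu_0}=\frac q{\tau(\tilde u)}=\frac12\Big(1+\frac{r^2}{\tau(u)^2}\Big)+O^*(\varepsilon)<2. \tag{7.4}$$
Thus $x$ lifts to the inner chart. We write $\tilde p=(\tilde u,\tau(\tilde u))$.

If $r=\tau(u)$, then $dQ(u)=0$. So in this case $\tilde p=p$, and the functions $F$ of the two charts have the same value $A(\sigma(u),x)$. When $\tau$ is the bottom of a shell we can therefore glue $z_i$, on $r\ge\tau(u)$, to the function $z_i^j$ of the inner lift, on $r\le\tau(u)$. Let $\zeta_{\tau,i}$ be the glued function, truncated to take values in $[\frac13,\frac23]$.

We now use the induction hypothesis. The function $\chi=\min(1,\max(r,\kappa)/\delta)$ is continuous on $\mathbb R^n$, and $|\nabla\chi|\le2/\delta$ almost everywhere. By $(\mathrm V'_{k-1})$ its variation along $\gamma$ is $\lesssim1$. Hence the times with $\chi\le\varepsilon/2$ are covered by few closed intervals on which $\chi\le\varepsilon$. At the other times (7.1) implies $|\nabla\varphi|\delta\le2/\varepsilon$, so their $\mu$-measure is $\lesssim1$ by $(\mathrm V_{k-1})$.

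Consider also the bounded functions
$$\frac{\tau(u)}{\tau(u)+\delta}\ \text{ on }\mathcal O,\qquad\psi(\tilde p)\ \text{ on }\mathcal O_\tau, \tag{7.5}$$
where in the second case $\tau$ is the bottom of a shell and $\psi\in\Phi^j$. Their gradients are $\lesssim1/\delta$. By $(\mathrm V'_{k-1})$ we can cut our intervals into few intervals $I$ such that $|I|\le\eta$ and each function (7.5) has variation at most $\eta$ on the part of $I$ where it is defined. Here $\eta\le\varepsilon$ is small. It remains to prove $\mu(I)\lesssim1$ for one such $I$.

On $I$ the point $u$ stays in one component of $U\setminus Y$. Suppose that $\tau(u)\le2\max(r,\kappa)$ at some time in $I$. Then $\tau/(\tau+\delta)\le3\varepsilon$ throughout $I$, so $\tau<5\varepsilon\delta$. Consequently *every closed subinterval of $I$ on which $r\le\tau(u)$ is a regular arc of the inner chart of $\tau$*. Every $\tau$ used below satisfies this supposition.

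7.4. *Loops.* Let $\mathcal G$ consist of the control functions of the outer chart and of all inner charts, regarded as functions of $x$, together with the $\zeta_{\tau,i}$ and the functions $\operatorname{sign}(r-\tau(u))$. By Lemma 1.1 the next lemma completes the induction.

LEMMA 7.2. *Every loop $J\subset I$ satisfies $\mu(J)\lesssim1$.*

*Proof.* If $r\le\kappa$ on $J$, then $J$ is a regular arc of the inner chart of $\kappa$. The claim follows from (7.1) and Proposition 6.4.

Otherwise let $j$ be the largest index such that $r\ge\rho_j/2$ at some time in $J$. Then $\rho_j\ge\kappa$, and $r<\rho_{j+1}/2$ on $J$. There are three cases.

*Case 1. $r\le2^{2L+1}\rho_j$ on $J$.* Choose $\tau=2^m\rho_j$ with $\frac12\le\max_Jr/\tau\le1$. Then $J$ is a regular arc of the inner chart of $\tau$. Since $J$ is a loop, Proposition 6.4 gives $\int_J|\nu'|\lesssim\eta$. By (7.4), $r\ge\tau(u)/4$ throughout $J$. So (7.1) implies $\tau(\tilde u)|\nabla\varphi|\le5$, and Proposition 6.4 bounds $\mu(J)$.

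*Case 2. $r\ge2\rho_j$ on $J$.* By Lemma 4.3, $J$ is a regular arc of the outer chart. Again Proposition 6.4 bounds $\mu(J)$.

*Case 3. The ratio $r/\rho_j$ takes on $J$ a value below $2$ and a value above $2^{2L+1}$.* We show that this is impossible.

The sign of $r-2^{L+1}\rho_j$ is the same at both ends of $J$. So the loop crosses one of the ranges (7.3) completely in both directions. Let $\mathcal S=\{\tau\le r\le2^{L_0}\tau\}$ be a shell in that range. It lies below $\rho_{j+1}$. The points $p(t)$ and $\tilde p(t)$ of $\mathcal S$ considered below have second coordinate $O(\varepsilon)$ times the distance of their first coordinate to $Y$. By Lemma 4.3 they are regular for the outer chart, and at them
$$r|\nabla\psi|\le\varepsilon_2\quad(\psi\in\Phi^j),\qquad r|\nabla\log(r/\rho_j)|\le2.$$

*The two crossings use different groups.* Each crossing of $\mathcal S$ splits into few arcs lying in single groups. So there are arcs $J_+,J_-\subset J$ in $\mathcal S$, lying in groups $a$ and $b$, on which $\log(r/\rho_j)$ respectively increases and decreases by an amount $\gtrsim L_0$. On both arcs $\int(v+e)\lesssim1$, by Proposition 6.4. These implied constants do not depend on $L_0$. For large $L_0$, (6.5) gives
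$$\int_{J_+}\lambda_a\gtrsim L_0,\qquad-\int_{J_-}\lambda_b\gtrsim L_0. \tag{7.6}$$
Since the signs (7.2) are constant, $\lambda_a>0>\lambda_b$ on all of $\mathcal S$. In particular $a\ne b$.

Among the indices with $\min(a,b)\le i<\max(a,b)$, choose $i$ with the largest $\Delta_i$. The same $i$ serves on all of $\mathcal S$. By (6.3), $|V_m-V_a|\lesssim r\Delta_i$ for every $m$ between $a$ and $b$, inclusive. As $\lambda_a$ and $\lambda_b$ have opposite signs, it follows that at the points in question
$$|\lambda_m|\lesssim\Delta_i,\qquad|e_m^j-e_a^j|\lesssim\varepsilon_2\Delta_i. \tag{7.7}$$

*The groups are far apart.* We claim that
$$\Delta_i\ge C_0e_i^j\quad\text{on }\mathcal S. \tag{7.8}$$
If not, the reverse inequality holds on all of $\mathcal S$. For small $\varepsilon_2$, (7.7) then gives $\lambda_a\lesssim\Delta_i\le2C_0e_a^j$ on $J_+$. Each $d\psi(V_a)$, $\psi\in\Phi^j$, has constant sign, and $\psi$ is bounded. So (6.5) gives $\int_{J_+}e_a^j\lesssim1$. For large $L_0$ this contradicts (7.6).

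By (7.8) the index $i$ is a barrier, and it separates the groups $a$ and $b$. Thus $z_i\le\frac12$ on one of the arcs $J_\pm$, and $z_i\ge\frac12$ on the other. On neither arc can $z_i$ stay in $[\frac13,\frac23]$. For then Lemma 6.2 and (7.7) would give $|\lambda_a|+|\lambda_b|\lesssim v$ on that arc, contrary to (7.6). Hence *the function $\zeta=\zeta_{\tau,i}$ takes both values $\frac13$ and $\frac23$ on $J$.*

*The function $\zeta$ is almost monotone.* It is continuous along $J$. The parts of $J$ where $r\ge\tau(u)$ are regular arcs of the outer chart, and there $\zeta$ does not decrease, by Lemma 6.2.

Consider a time at which $r<\tau(u)$ and $\frac13<\zeta<\frac23$. Let $\tilde v$ be the function $v$ of the inner chart and put $\tilde e=1+|d\Phi^j(\tilde p')|$. We evaluate $\Delta_i,V_i,\lambda_i,e_i^j$ at $\tilde p\in\mathcal S$. Let $\tilde V$ be the field (5.2) of the inner chart for the restriction of $c_i$, regarded as a vector tangent to the graph of $\tau$. By (5.2) it is the orthogonal projection of $V_i$ onto the tangent space of this graph, for the metric $|d\sigma|^2+dr^2$. So
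$$|V_i-\tilde V|\le|(dr-d\tau)(V_i)|=\tau|\lambda_i|\lesssim\tau\Delta_i.$$
By (5.4),
$$|\tilde p'-\tilde V|\lesssim\tau(\tilde v+\tilde e+\Delta_i).$$
The vector $\tilde p'-\tilde V$ is tangent to the graph, and along the graph the functions of $\Phi^j$ have derivatives $O^*(\varepsilon)/\tau$. Therefore
$$\tilde e\le e_i^j+O^*(\varepsilon_2)\Delta_i+O^*(\varepsilon)(\tilde v+\tilde e+\Delta_i).$$
With (7.8) this gives
$$\tilde e\le3\Delta_i+O^*(\varepsilon)\tilde v. \tag{7.9}$$

By the choice of $\Phi^j$ we may apply (5.5) in the inner chart:
$$\zeta'\ge\frac{\tilde v}{\Delta_i}\Big(\frac{\tilde v}4-C\tilde e\Big)-C\tilde e.$$
If the bracket is negative, then $\tilde v<4C\tilde e$, and (7.9) shows that $\tilde v/\Delta_i=O(1)$. So in all cases $\zeta'\ge-O(\tilde e)$.

By the choice of $I$, the integral of $\tilde e$ over all these times is $\lesssim\eta$. Thus the total decrease of $\zeta$ on $J$ is $\lesssim\eta$. Since $J$ is a loop, the total increase is $\lesssim\eta$ too. For small $\eta$ the function $\zeta$ cannot take both values $\frac13$ and $\frac23$. This contradiction excludes Case 3. □

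*Proof of Theorem 7.1.* We have proved $(\mathrm V_{n-1})$. The first assertion follows from $(\mathrm V'_{n-1})$ and Lemma 4.1.

Let $E$ be simple, closed and nonempty. The set $\gamma^{-1}(E)$ has finitely many components. For $R$ large, $\min(1,R\operatorname{dist}(\gamma(t),E))$ reaches the value $1$ between any two of them. Its variation is $\lesssim1$ independently of $R$, so there are few components.

Any simple set is a Boolean combination of at most $n+1$ closed simple sets. This follows by iterating $E=\overline E\setminus(\overline E\setminus E)$, since the dimension drops at each step. The second assertion follows. □

## 8. Consequences

*Proof of Theorem A.* It suffices to bound the number of components on a compact time interval, independently of its length $T$. Rescale this interval to $[0,1]$, so that $\gamma'=T\nabla f(\gamma)$. Let $U$ be the domain of $f$. For large $R$ the arc lies in
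$$K=\{x;\ |x|\le R,\ \operatorname{dist}(x,\mathbb R^n\setminus U)\ge1/R\}.$$
It is admissible for $\Omega=\mathbb R^n$, $A(y,x)=Tf(x)$ and $B=0$. The complexity of these data is bounded independently of $T$ and $R$. Apply Theorem 7.1. □

*Proof of Theorem B.* We first replace $\Gamma$ by a simple convex set. By John's theorem there are affine coordinates on the affine hull of $\Gamma$ in which $\Gamma$ contains the unit ball and lies in the ball of radius $n$. Let $\alpha=1/(2D^2)$ and let $\Gamma_0$ be the convex hull of an $\alpha$-net of $\Gamma$ with few points. Then $\Gamma\subset\Gamma_0+\alpha\Gamma$, and comparison of support functions gives $(1-\alpha)\Gamma\subset\Gamma_0$. So $\Omega=(1-\alpha)^{-1}\Gamma_0$ satisfies
$$\Gamma\subset\Omega\subset(1+D^{-2})\Gamma.$$
It is a union of few simplices, hence simple.

Chebyshev's inequality on rays from the origin gives $\max_\Omega|g|\le8\max_\Gamma|g|$ for polynomials $g$ of degree at most $D$. In one variable, Markov's inequality gives $|J|\max_J|g|\le8D^2\int_J|g|$ on any interval $J$. Therefore, for $J\subset I$,
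$$|J|\max_{J\times\Omega}\|D_xX-D_xX^T\|\le64D^2\int_J\omega.$$
Cut $I$ into at most $1+128D^2\int_I\omega$ intervals on which the right side is at most $\frac12$. It suffices to treat one of them. After an affine change of time, it is $[0,1]$ and $\|D_xX-D_xX^T\|\le\frac12$ on $[0,1]\times\Omega$.

We make the system autonomous by adding the variable $x_0=\Lambda t$. The field
$$\hat X(x_0,x)=(\Lambda,\,X(x_0/\Lambda,x))$$
has degree at most $D$. For large $\Lambda$ it satisfies $\|D\hat X-D\hat X^T\|\le1$ on $\hat\Omega=[0,\Lambda]\times\Omega$. For $y,x\in\mathbb R^{n+1}$ put $w=x-y$ and
$$A(y,x)=\int_0^1\langle\hat X(y+sw),w\rangle\,ds.$$
This is a polynomial of degree at most $D+1$. Writing $R(s)=(D\hat X^T-D\hat X)(y+sw)$ and integrating by parts, we find
$$\nabla_xA-\hat X(x)=\int_0^1sR(s)w\,ds,\qquad\nabla_yA+\hat X(y)=\int_0^1(1-s)R(s)w\,ds.$$
So the curve $(\Lambda t,\gamma(t))$ is admissible, with $K=\hat\Omega$ and $B=\hat X$. Theorem 7.1 in dimension $n+1$ completes the proof. □

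COROLLARY 8.1. *Let $f$ be a polynomial of degree at most $d$ on $\mathbb R^n$, and let $\gamma$ be a nonconstant maximal trajectory of $\nabla f$.*

(a) *The total curvature of $\gamma$ is at most $d^C$.*

(b) *For every $x_0\in\mathbb R^n$, the radial projection of $\gamma$ from $x_0$ has length at most $d^C$, and $|\gamma-x_0|$ has at most $d^C$ intervals of monotonicity.*

(c) *For any other trajectory $\gamma_1$, the function $|\gamma(t)-\gamma_1(t)|$ has at most $d^C$ intervals of monotonicity.*

*Proof.* Let $g$ be a coordinate of $\nabla f/|\nabla f|$ or of $(x-x_0)/|x-x_0|$. By Theorem A each level set of $g\circ\gamma$ has at most $d^C$ components. Integrating over the levels in $[-1,1]$ bounds the variation of $g\circ\gamma$. This proves (a) and the first part of (b). For the second part, apply Theorem A to the polynomial $\langle x-x_0,\nabla f\rangle$. For (c), note that $(\gamma,\gamma_1)$ is a gradient trajectory of $f(x)+f(y)$, and use the polynomial $\langle x-y,\nabla f(x)-\nabla f(y)\rangle$. □

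For polynomials, part (b) makes the uniform bound of [KMP, Theorem 8.1] global and independent of the coefficients.

## 9. Riemannian metrics

We pass to induced metrics by the device of [KMP, Section 9].

THEOREM 9.1. *Let $M\subset\mathbb R^n$ be a semialgebraic analytic submanifold, $f$ a semialgebraic analytic function on $M$, and $E\subset M$ a semialgebraic set, all of complexity at most $D$. For every trajectory $\gamma$ of the gradient of $f$ in the induced metric, $\gamma^{-1}(E)$ has at most $D^{C(n)}$ components.*

*Proof.* Let $U$ be the set of points near which the nearest point projection $\pi$ onto $M$ is well defined and $C^1$. It is a simple open neighborhood of $M$, and $f\circ\pi$ is simple and $C^1$ on it. The analytic curve $\gamma$ is a Euclidean gradient trajectory of $f\circ\pi$. The proof of Theorem A used nothing more. □

For analytic data there is no degree, but the bound is still independent of the trajectory.

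THEOREM 9.2. *Let $f$ be an analytic function on an analytic Riemannian manifold $M$. Every point of $M$ has a neighborhood $W$ with the following property. For each subanalytic $E\subset M$ there is an integer $m$ such that, for every gradient arc $\gamma$ of $f$ contained in $W$, the set $\gamma^{-1}(E)$ has at most $m$ components.*

*Proof.* Sections 1 and 4–7 admit a second reading. Let the data range over fixed globally subanalytic families. Let *simple* mean belonging to a globally subanalytic family determined by these, and let *few* and $\lesssim$ refer to constants determined by these. The three facts listed in Section 1 then hold by o-minimality [DM].

Algebraic equations were used only in Lemma 4.1, to bound $R$ when a simple function $h>0$ on $[0,1]$ satisfies $|h'/h|\ge R$. If $R$ were unbounded in a family, we could choose $h$ definably in terms of $R$. Then $\max(h(1)/h(0),\,h(0)/h(1))$ would be a globally subanalytic function of $R$ at least as large as $\exp R$. This contradicts polynomial boundedness, as in [Di, Lemma 2.2]. So Theorem 7.1 holds in the second reading.

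By the Janet–Cartan theorem, a neighborhood of the given point embeds analytically and isometrically in a Euclidean space; see [KMP, Theorem 9.2]. Let $W$ be a smaller compact subanalytic neighborhood, and let $\pi$ be the analytic tubular projection. Apply Theorem 7.1 with $\Omega$ the whole space, $K=W$, $B=0$ and $A=T\,f(\pi(x))$. The duration $T$ of the arc is a parameter of this family, so the bound does not depend on it. □
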